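\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{conjecture}[equation]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Bs}{Bs}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\GG}{\mathbb G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
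\newcommand{\cM}{\mathcal M}
\newcommand{\cA}{\mathcal A}
\newcommand{\m}{\mathfrak m}
\newcommand{\kbar}{\overline{k}}

\begin{document}

\title{Approximating rational points on projective varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
McKinnon and Satriano proved that a canonically bounded point of a $\QQ$-factorial terminal split toric variety is approximated at least as well along a rational curve as along any Zariski dense sequence. We extend this to all normal $\QQ$-Gorenstein projective varieties, with the curve defined over a finite extension of the ground field. The extension cannot be avoided. Under Vojta's conjecture, the result applies to every smooth point of every projective variety. The proof rests on a sharp form of bend and break. This also shows that an $n$-dimensional Fano variety with canonical singularities, other than $\PP^n$, is covered by rational curves of anticanonical degree at most $n$.
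\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The theorems of Dirichlet and Roth determine how fast the height of a rational number must grow as it approaches a given algebraic number. The same question makes sense for a point $P$ on a projective variety $X$ over a number field $k$, once one chooses a place $v$ to measure distances and a divisor $D$ to measure heights. Following \cite{McK,MR}, a sequence $\{x_i\}$ in $X(k)$ converging to $P$ has an \emph{approximation constant} $\alpha_{P,\{x_i\}}(D)$, which is small when the approximation is good. Its infimum over all sequences is written $\alpha_P(D)$, and its infimum over the sequences in a subvariety $Z$ is written $\alpha_{P,Z}(D)$. Work on these constants has been guided by the following statement of McKinnon.

\begin{conjecture}[{\cite[Conjecture 2.7]{McK}}]\label{conj:curve}
If $D$ is ample and $P\in X(k)$ lies on a rational curve defined over $k$, then $\alpha_{P,C}(D)=\alpha_P(D)$ for some curve $C\subseteq X$.
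\end{conjecture}

Huang \cite{Hu} verified this at points of the torus of a smooth split toric variety with simplicial pseudo-effective cone. McKinnon and Satriano \cite[Theorem 1.5]{MS} compared curves with \emph{Zariski dense} sequences. On a $\QQ$-factorial terminal split toric variety, under a Vojta-type hypothesis on $P$, they found a rational curve that does at least as well as every such sequence. Monahan and Satriano \cite{MoS} extended this to split horospherical varieties. Lehmann, McKinnon and Satriano \cite{LMS} proved it for split surfaces, and hence for all smooth surfaces after a finite extension of $k$. They conjectured that on any smooth projective variety some proper subvariety does at least as well as every dense sequence \cite[Conjecture 1.7]{LMS}, and proposed to attack this by finding rational curves of anticanonical degree at most $\dim X$.

In this paper we prove the comparison with dense sequences in every dimension, with no group action. The hypothesis on $P$ is the following one from \cite{LMS}, stated here for possibly singular varieties.

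\begin{definition}\label{def:bounded}
Let $X$ be a normal $\QQ$-Gorenstein projective variety over $k$. A point $P\in X(k)$ is \emph{essentially bounded} if $\alpha_{P,\{x_i\}}(-K_X+A)\geq\dim X$ for every ample $\QQ$-divisor $A$ and every Zariski dense sequence $\{x_i\}$.
\end{definition}

The \emph{canonical boundedness} used in \cite{MS} is the same inequality with $A=0$, and it implies essential boundedness. For a nef divisor $D$, put
\[
\ell_P(D)=\min\{D\cdot C : C\subseteq X_{\kbar}\text{ is an irreducible rational curve through }P\},
\]
with $\min\varnothing=\infty$. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $X$ be a normal $\QQ$-Gorenstein projective variety over a number field $k$, let $P\in X(k)$ be essentially bounded, and let $D$ be a nef and big $\QQ$-Cartier divisor. Then
\[
\ell_P(D)\leq\alpha_{P,\{x_i\}}(D)
\]
for every Zariski dense sequence $\{x_i\}$.
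\end{theorem}

A rational curve $C$ through $P$ satisfies $\alpha_{P,C}(D)\leq D\cdot C$ over every sufficiently large number field. Since Vojta's Main Conjecture implies essential boundedness on smooth varieties, we obtain:

\begin{theorem}\label{thm:vojta}
Assume Vojta's Main Conjecture. Let $X$ be a projective variety over $k$, let $D$ be a nef and big $\QQ$-Cartier divisor, and let $P\in X(k)$ be a smooth point lying on a rational curve over $\kbar$. Then there are a finite extension $k'/k$ and a rational curve $C$ through $P$, defined over $k'$, with the following property. Over every finite extension $k''$ of $k'$, and at every place of $k''$,
\[
\alpha_{P,C}(D)\leq\alpha_{P,\{x_i\}}(D)
\]
for all Zariski dense sequences $\{x_i\}$ in $X(k'')$. If $D$ is ample, the inequality also holds for every sequence that is dense in a subvariety smooth at $P$.
\end{theorem}

If no rational curve passes through $P$, the same proof shows that all these sequences have infinite approximation constant. Thus Vojta's conjecture implies \cite[Conjecture 1.7]{LMS} after a finite extension, in every dimension at least $2$. A proof of Vojta's conjecture has recently been announced \cite{OAI}. Granting it, Theorem \ref{thm:vojta} is unconditional; we make no other use of that work.

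For split toric varieties no extension is needed. We recover the theorem of \cite{MS}, without the assumptions that $X$ is $\QQ$-factorial and terminal.

\begin{corollary}\label{cor:toric}
Let $X$ be a $\QQ$-Gorenstein projective split toric variety over $k$, let $P\in X(k)$ be essentially bounded, and let $D$ be a nef $\QQ$-Cartier divisor. Then there is a rational curve $C$ over $k$, unibranch at $P$, such that $\alpha_{P,C}(D)\leq\alpha_{P,\{x_i\}}(D)$ for every Zariski dense sequence $\{x_i\}$.
\end{corollary}

\begin{remark}
One cannot take $k'=k$ in Theorem \ref{thm:vojta}. In Section \ref{sec:field} we give a non-split toric surface over $\QQ$ on which a dense sequence does strictly better than every curve.
\end{remark}

\begin{remark}
Like the theorem of \cite{MS}, Theorem \ref{thm:vojta} does not imply Conjecture \ref{conj:curve} in dimension greater than $2$. It says nothing about a sequence whose closure is a proper subvariety singular at $P$.
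\end{remark}

These results come from an unconditional geometric theorem. If $X$ is a smooth uniruled complex projective variety and $L$ is a nef and big $\QQ$-divisor, let $\ell(L)$ be the least $L$-degree of a free rational curve. Equivalently, it is the least $L$-degree of a rational curve through a very general point.

\begin{theorem}\label{thm:geom}
Let $X$ be a smooth uniruled complex projective variety of dimension $n$, let $L$ be a nef and big $\QQ$-divisor, and put $\ell=\ell(L)$. Then one of the following holds.
\begin{enumerate}
\item[(a)] The divisor $K_X+\frac n\ell L$ is pseudo-effective.
\item[(b)] There is a birational map $\varphi\colon\PP^n\dashrightarrow X$ taking a general line to a curve of $L$-degree less than $\frac{n+1}{n}\ell$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:fano}
Let $Y\not\simeq\PP^n$ be an $n$-dimensional complex Fano variety with canonical singularities. Then every point of $Y$ lies on a rational curve $C$ with $-K_Y\cdot C\leq n$.
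\end{corollary}

This settles the Fano case of a question posed in \cite[\S3]{LMS}. With $2n$ in place of $n$, alternative (a) always holds by Miyaoka--Mori \cite{MM} and \cite{BDPP}. The optimal bend and break of Jovinelly, Lehmann and Riedl \cite{JLR} lowers $2n$ to $n+1$. That bound would lose a factor $\frac{n}{n+1}$ in Theorem \ref{thm:main}, and so would not give the comparison with a curve.

For smooth $Y$, Corollary \ref{cor:fano} is due to Cho, Miyaoka and Shepherd-Barron \cite{CMSB}; see also \cite{Ke}. A singular version, with a hypothesis on all the rational curves of an extremal ray, is the subject of \cite{FJLR}. In our setting only curves through a general point are constrained, so the families we study may split.

The proof of Theorem \ref{thm:geom} does not use the minimal model program. In Section \ref{sec:induction} we bound the dimension of a family of maps from a curve to $X$ by induction on the degree. As in \cite{Mo,MM,JLR}, we fix many points and break off rational curves; the gain comes from counting the parameters lost at each break. In Sections \ref{sec:quasilines} and \ref{sec:projective} we treat the case in which the bound fails to give (a).

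\section{Approximation constants and Vojta's conjecture}

Varieties are geometrically integral. Absolute values, logarithmic heights $h_D$ and distances are normalized relative to the ground field, as in \cite{MR}. A \emph{sequence} always consists of distinct rational points converging $v$-adically to $P$. Writing $\lambda(x)=-\log\dist_v(P,x)$, we have
\[
\alpha_{P,\{x_i\}}(D)=\limsup_{i\to\infty}\frac{h_D(x_i)}{\lambda(x_i)}.
\]
In particular, passing to a subsequence does not increase $\alpha$. We use Liouville's inequality in the following form.

\begin{lemma}\label{l:liouville}
Let $s$ be a global section of a line bundle $M$ on $X$ whose germ at $P\in X(k)$ lies in $\m_P^jM$, where $j\geq0$. Then $h_M(x)\geq j\lambda(x)-O(1)$ for all $x\in X(k)\smallsetminus\{P\}$ with $s(x)\neq0$.
\end{lemma}

\begin{proof}
Choose an adelic metric on $M$, so that $h_M(x)=\sum_w-\log\|s(x)\|_w$. Each term is bounded below, and outside a fixed finite set of places each term is non-negative. At $v$ we have $\|s(x)\|_v\ll\dist_v(P,x)^j$.
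\end{proof}

On a curve of positive geometric genus, the approximation constant of an ample divisor is infinite; see \cite{MR}. For rational curves there is an exact formula.

\begin{theorem}[{\cite[Theorem 2.16]{MR}}]\label{thm:curve}
Let $\nu\colon\PP^1_k\to C$ be the normalization of a curve through $P$, and let $D$ be nef. Then
\[
\alpha_{P,C}(D)=\min_{Q\in\nu^{-1}(P)}\frac{D\cdot C}{r_Qm_Q}.
\]
Here $m_Q$ is the multiplicity of the branch at $Q$, only points $Q$ defined over $k_v$ are counted, and $r_Q$ is $1$ if $Q$ is $k$-rational and $2$ otherwise.
\end{theorem}

Vojta's Main Conjecture \cite{Vo} concerns a smooth projective variety $X$, a normal crossings divisor $\Delta$, an ample divisor $A$ and a finite set $S$ of places. It asserts that for each $\epsilon>0$ the inequality $m_S(\Delta,x)+h_{K_X}(x)\leq\epsilon h_A(x)+O(1)$ holds for the rational points of a dense open set. We need it only through the next result.

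\begin{proposition}[{\cite[Proposition 1.4]{LMS}}]\label{prop:vojta}
If Vojta's Main Conjecture holds for a smooth projective variety $X$ over $k$, then every point of $X(k)$ is essentially bounded.
\end{proposition}

\section{Reduction of Theorem \ref{thm:main} to Theorem \ref{thm:geom}}

We use the basic theory of free and very free rational curves from \cite{Ko}. We also use two results of \cite{BDPP} on a smooth complex projective variety $X$. A divisor is pseudo-effective if it has non-negative degree on all curves that move in a covering family, and $K_X$ is pseudo-effective if $X$ is not uniruled.

Note that for $A$ ample, $\ell(L+\epsilon A)$ tends to $\ell(L)$ as $\epsilon\to0^+$. Indeed, it lies between $\ell(L)$ and $(L+\epsilon A)\cdot C$, where $C$ computes $\ell(L)$.

The first lemma explains how alternative (b) is used. The device of taking lines through a base point appears in \cite[\S5]{MS} and \cite[\S3]{LMS}.

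\begin{lemma}\label{l:lines}
Let $X$, $L$ and $\ell$ be as in Theorem \ref{thm:geom}. Let $\varphi\colon\PP^n\dashrightarrow X$ be any birational map, and let $d$ be the $L$-degree of the image of a general line. Put
\[
c=d-\ell\geq0,\qquad\theta=(n+1)\ell-nd,
\]
so that $nc+\theta=\ell$. If $p\colon W\to X$ and $q\colon W\to\PP^n$ resolve $\varphi$, with $W$ smooth, and $H$ is a hyperplane, then
\[
p^*L+cK_W\sim_\QQ\theta q^*H+E
\]
for an effective $\QQ$-divisor $E$.
\end{lemma}

\begin{proof}
Write $p^*L\sim_\QQ dq^*H-F$ and $K_W\sim-(n+1)q^*H+R$, with $F$ and $R$ exceptional for $q$. Since $\theta=d-(n+1)c$, it is enough to prove $F\leq cR$. Both $d$ and $F$ are linear in $L$. By continuity and scaling we may therefore assume that $L$ is very ample. Then $\varphi^*|L|$ is a linear system of degree $d$ without fixed components, and $F$ is the fixed part of its pullback to $W$.

Let $\mu$ be the multiplicity of this system at a point $z\in\PP^n$. The line joining $z$ to a very general point maps to a curve of degree at most $d-\mu$. Hence $\mu\leq c$, and some member $M$ of the system has multiplicity at most $c$ throughout a neighbourhood of $z$. If $c=0$, this shows $F=0$.

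If $c>0$, we use the standard fact that a smooth variety with an effective $\QQ$-divisor of multiplicity at most $1$ at every point is a canonical pair. Applied to $\frac1cM$, it gives $F\leq cR$ over a neighbourhood of $z$. As $z$ was arbitrary, the lemma follows.
\end{proof}

For the rest of this section we assume Theorem \ref{thm:geom}.

\begin{proposition}\label{prop:sections}
Let $X$ be a normal $\QQ$-Gorenstein projective variety of dimension $n$ over $k$, let $P\in X(k)$, and let $D$ be nef and big. For every real number $\gamma\leq\ell_P(D)$ there are rational numbers $c,\theta\geq0$, with $nc+\theta\geq\gamma$, that have the following property. For each rational $\epsilon>0$ and sufficiently divisible $r$, the divisor $r((1+\epsilon)D+cK_X)$ has a non-zero section lying in $\m_P^{r\theta}$.
\end{proposition}

\begin{proof}
Neither $\ell_P(D)$ nor the existence of such a section changes when we extend scalars to $\CC$, so we work over $\CC$. Let $\pi\colon X'\to X$ be a resolution and put $L=\pi^*D$. If $L+cK_{X'}$ is pseudo-effective, then $(1+\epsilon)L+cK_{X'}$ is big. Pushing forward shows that the pair $(c,0)$ has the required sections. If $X'$ is not uniruled, this applies to every $c$ and we are done.

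So let $X'$ be uniruled and put $\ell=\ell(L)$. A covering family of degree $\ell$ has a limit that is a connected cycle of rational curves meeting $\pi^{-1}(P)$. Its image in $X$ has positive degree, and so has a component through $P$. Thus $\ell_P(D)\leq\ell$. In case (a) of Theorem \ref{thm:geom} we take $(c,\theta)=(\ell/n,0)$.

In case (b), let $d$, $c$ and $\theta>0$ be as in Lemma \ref{l:lines}, applied to $X'$, and put $\chi=\pi\circ\varphi$. There are two possibilities.

Suppose first that the graph of $\chi$ contains a point $(z,P)$ with $\chi$ undefined at $z$. Fix a very general point $z'\in\PP^n$. Choose an arc $z_\tau\to z$ with $\chi(z_\tau)\to P$, such that for $\tau\neq0$ the line joining $z'$ to $z_\tau$ avoids the indeterminacy locus of $\varphi$. These lines form a ruled surface. The forms defining $\chi$ have an isolated common zero on this surface at the point $z$ of the special fibre.

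Resolve the map from the surface to $X$. The exceptional tree over $z$ is not contracted, and its image contains $P$. The strict transform of the special line has $D$-degree at least $\ell$, while the whole fibre has $D$-degree $d$. Hence $\ell_P(D)\leq d-\ell=c$. Since $L+cK_{X'}$ is pseudo-effective by Lemma \ref{l:lines}, the pair $(c,0)$ works.

Otherwise, the fibre of the graph over $P$ is a complete subset of the domain of $\chi$. It is finite, because $\chi$ is given by forms of positive degree. By Zariski's main theorem, $\chi^{-1}$ is a morphism near $P$. In Lemma \ref{l:lines}, choose $H$ through $\chi^{-1}(P)$ and push forward to $X$. Near $P$, the image of $q^*H$ is a Cartier divisor containing $P$. So $r(D+cK_X)$ has a non-zero section in $\m_P^{r\theta}$, which we multiply by a section of $r\epsilon D$. As $nc+\theta=\ell\geq\ell_P(D)$, the pair $(c,\theta)$ works.
\end{proof}

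\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix a real number $\gamma\leq\ell_P(D)$ and a rational $\epsilon>0$, and take $c$ and $\theta$ from Proposition \ref{prop:sections}. Since $D$ is big, there is an ample $\QQ$-divisor $A$ such that $\epsilon D-cA$ is $\QQ$-linearly equivalent to an effective divisor. Lemma \ref{l:liouville} then gives
\[
(1+2\epsilon)h_D(x)\geq c\,h_{-K_X+A}(x)+\theta\lambda(x)-O(1)
\]
on a dense open set. The terms of $\{x_i\}$ in this open set still form a Zariski dense sequence. Dividing by $\lambda(x_i)$ and using essential boundedness, we find
\[
(1+2\epsilon)\,\alpha_{P,\{x_i\}}(D)\geq nc+\theta\geq\gamma.
\]
Now let $\epsilon\to0$ and $\gamma\to\ell_P(D)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:vojta}]
Let $C$ compute $\ell_P(D)$. Choose $k'$ so that $C$, and a point of its normalization over $P$, are defined over $k'$. By Theorem \ref{thm:curve}, we have $\alpha_{P,C}(D)\leq\ell_P(D)$ over every $k''$ and at every place.

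Let $Z$ be $X_{k''}$ or, when $D$ is ample, any subvariety of it that is smooth at $P$. Take a resolution of $Z$ that is an isomorphism near $P$. The pullback of $D$ is nef and big, and rational curves through $P$ on the resolution map birationally to rational curves through $P$ on $X$. Proposition \ref{prop:vojta} and Theorem \ref{thm:main} therefore give $\alpha_{P,\{x_i\}}(D)\geq\ell_P(D)$ for every sequence dense in $Z$.
\end{proof}

It remains to prove Theorem \ref{thm:geom}, which occupies the next three sections.

\section{Induction step: breaking off a rational tail}\label{sec:induction}

In this section the ground field is algebraically closed, of any characteristic. Let $X\subseteq\PP^N$ be a projective variety of dimension $n\geq1$. Suppose we are given a dense open set $X^\circ\subseteq X$ and positive integers $\ell$ and $m\leq2\ell$ such that:
\begin{enumerate}
\item[(i)] every rational curve meeting $X^\circ$ has degree at least $\ell$;
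\item[(ii)] for each $z\in X^\circ$, the rational curves through $z$ of degree less than $m$ lie in a proper closed subset of $X$.
\end{enumerate}
Put
\[
\rho=\max\Big(\frac n\ell,\frac{n+1}{m}\Big).
\]
Let $B$ be a smooth projective curve. Call a morphism $B\to X$ \emph{good} if its image meets $X^\circ$. Our aim is the following bound.

\begin{proposition}\label{prop:dimension}
Every irreducible family of good morphisms $B\to X$ of degree $d$ has dimension at most $\rho d+n$.
\end{proposition}

\subsection{Quasimaps and their tails}

A \emph{quasimap} of degree $d$ is a line bundle $\cL$ of degree $d$ on $B$ with a non-zero tuple $s\in H^0(B,\cL)^{N+1}$ satisfying the equations of $X$, taken up to isomorphism. Quasimaps form a closed subscheme $Q_d$ of a Quot scheme, so $Q_d$ is projective.

Removing the common zeros of the coordinates identifies $s$ with a pair $(f,\beta)$. Here $f\colon B\to X$ is a morphism, $\beta=\sum\beta_b\,b$ is an effective divisor, and $\deg f+\deg\beta=d$. The points with $\beta_b>0$ are the \emph{base points}. We call $s$ good if $f$ is good. Goodness is an open condition, and $\beta_b$ is upper semicontinuous in $(s,b)$.

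Suppose that $(f,\beta)$ is the limit of a family of morphisms over a smooth pointed curve $(T,0)$. Resolve the map $B\times T\dashrightarrow X$ by blowing up points of the special fibre. The part of the new fibre lying over a base point $b$ pushes forward to a $1$-cycle on $X$, which we call the \emph{tail} at $b$. It is connected, its components are rational, and it contains $f(b)$.

The tail at $b$ has degree $\beta_b$. To see this, write the pullback of $\cO(1)$ as the pullback of $\cL$ twisted by $-\sum E_b$, with $E_b$ exceptional over $b$. The divisor $E_b$ has degree $0$ on the total fibre and degree $\beta_b$ on the strict transform of $B$. So $-E_b$ has degree $\beta_b$ on the part of the fibre over $b$.

Let $\cF\subseteq Q_d$ be the closure of an irreducible family of good morphisms. Let
\[
\Gamma(\cF)\subseteq\cF\times B\times X
\]
be the closure of the set of triples $(s,b,s(b))$ with $s$ free of base points. It is irreducible of dimension $\dim\cF+1$. For a base point $b$ of $s=(f,\beta)\in\cF$, the triple $(s,b,y)$ lies in $\Gamma(\cF)$ exactly when $y$ lies on the tail at $b$ of some family in $\cF$ with limit $s$. By (i), for such a triple,
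\begin{equation}\label{eq:tail}
\beta_b\geq\ell\quad\text{if }f(b)\in X^\circ\text{ or }y\in X^\circ.
\end{equation}
Call a triple $(s,b,y)\in\Gamma(\cF)$ a \emph{good break} if $s$ is good, $b$ is a base point of $s$, and $y\in X^\circ$.

\subsection{Counting parameters}

\begin{lemma}\label{l:step}
Suppose that $\cF$ has a good break. Then there is an irreducible family $\cF'$ of good morphisms $B\to X$, of degree $d'<d$, such that
\[
\dim\cF-\dim\cF'\leq\rho\,(d-d').
\]
If $\rho>n/\ell$ and the given break has $\beta_b<m$, the inequality can be taken to be strict.
\end{lemma}

\begin{proof}
On $\Gamma(\cF)$ the vector $s(b)$ is proportional to $y$. So the locus $s(b)=0$ is locally defined by one equation, and its components have dimension $\dim\cF$. Take a component through the given break. It has a dense open subset $\Delta$ consisting of good breaks, on which $\deg\beta$ is constant and $(f,\beta,b,y)\mapsto f$ is a morphism. If the given break has $\beta_b<m$, we may assume the same on $\Delta$.

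Let $\cF'$ be the image of $\Delta$. We bound the dimension of the fibre over a given $f$. The fibre is a finite union of pieces, on each of which we fix the multiplicities of the base points, and which of them map into $X^\circ$. Since $f$ is good, the set $f^{-1}(X\smallsetminus X^\circ)$ is finite.

A base point $b'\neq b$ contributes no parameter if $f(b')\notin X^\circ$. Otherwise it contributes at most one, and $1\leq\rho\ell\leq\rho\beta_{b'}$ by \eqref{eq:tail}. For the pair $(b,y)$ there are three cases.
\begin{enumerate}
\item If $f(b)\notin X^\circ$, then $b$ lies in a finite set. So $(b,y)$ contributes at most $n$ parameters.
\item Suppose $f(b)\in X^\circ$ and $\beta_b<m$. As $m\leq2\ell$, a tail at $b$ has only one component meeting $X^\circ$. This component contains both $f(b)$ and $y$. By (ii), for fixed $b$ the point $y$ moves in dimension at most $n-1$. Again $(b,y)$ contributes at most $n$ parameters.
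\item If $f(b)\in X^\circ$ and $\beta_b\geq m$, then $(b,y)$ contributes at most $n+1\leq\rho m\leq\rho\beta_b$ parameters.
\end{enumerate}
In the first two cases $n\leq\rho\ell\leq\rho\beta_b$ by \eqref{eq:tail}, and the first inequality is strict when $\rho>n/\ell$. Adding up, the fibre has dimension at most $\rho\deg\beta=\rho(d-d')$, with strict inequality under the extra hypotheses.
\end{proof}

\begin{lemma}\label{l:break}
If $\dim\cF>\frac n\ell d+n$, then $\cF$ has a good break.
\end{lemma}

\begin{proof}
Put $j=\lfloor d/\ell\rfloor+1$, so that $j\ell>d$ and $\dim\cF>nj$. Choose a good morphism in $\cF$ and distinct points $b_1,\dots,b_j\in B$ whose images $y_1,\dots,y_j$ lie in $X^\circ$. The morphisms in $\cF$ that send each $b_i$ to $y_i$ form a set of positive dimension. So there is a non-constant map from a smooth complete curve $T$ to $\cF$ whose general member is such a morphism.

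Some member $s=(f,\beta)$ of this curve has a base point at $b_1$. Otherwise $B\times T\dashrightarrow X$ would be a morphism near $\{b_1\}\times T$ and would contract that curve, and the rigidity lemma would force the family to be constant.

Every triple $(s,b_i,y_i)$ lies in $\Gamma(\cF)$. By \eqref{eq:tail} and $j\ell>d$, some $b_i$ is not a base point of $s$. For this $i$ we have $f(b_i)=y_i$, so $s$ is good. Hence $(s,b_1,y_1)$ is a good break.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:dimension}]
We induct on $d$; the case $d=0$ is clear. If $\dim\cF\leq\frac n\ell d+n$, there is nothing to prove. Otherwise Lemmas \ref{l:break} and \ref{l:step} give
\[
\dim\cF\leq\dim\cF'+\rho(d-d')\leq\rho d+n.\qedhere
\]
\end{proof}

\section{Results on quasi-lines}\label{sec:quasilines}

Let $X\subseteq\PP^N$ be a smooth uniruled complex projective variety of dimension $n\geq2$. Put $L=\cO_X(1)$ and $\ell=\ell(L)$. Let $m$ be the smaller of $2\ell$ and the least degree of a very free rational curve, the latter being $\infty$ if there is none.

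By generic smoothness, the rational curves of degree less than $\ell$ lie in a proper closed subset $Z_1\subset X$. Likewise, the pairs of points joined by a rational curve of degree less than $m$ lie in a proper closed subset $Z_2\subset X\times X$. Then conditions (i) and (ii) of Section \ref{sec:induction} hold for
\[
X^\circ=\{z\in X\smallsetminus Z_1:\{z\}\times X\not\subseteq Z_2\}.
\]

\begin{proposition}\label{prop:psef}
Every irreducible curve $C$ meeting $X^\circ$ satisfies $-K_X\cdot C\leq\rho L\cdot C$. In particular, $K_X+\rho L$ is pseudo-effective.
\end{proposition}

\begin{proof}
We use Mori's reduction to positive characteristic \cite{Mo}. Let $B\to C$ be the normalization, of genus $g$. Spread out $X$, $X^\circ$, $Z_1$, $Z_2$ and $B\to X$ over a finitely generated ring. Morphisms $\PP^1\to X$ of bounded degree form a scheme of finite type over this ring. So (i) and (ii) continue to hold on the geometric fibre over a general closed point, of characteristic $p$ say, and $B\to X$ remains good there.

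Compose $B\to X$ with $e$ Frobenius morphisms. This gives a good morphism of degree $p^eL\cdot C$ from a curve of genus $g$. At that point the space of morphisms has dimension at least $-p^eK_X\cdot C+n(1-g)$. Proposition \ref{prop:dimension} gives
\[
-p^eK_X\cdot C+n(1-g)\leq\rho\,p^eL\cdot C+n.
\]
Letting $e\to\infty$ proves the inequality. The last assertion follows from \cite{BDPP}.
\end{proof}

If $\rho=n/\ell$, we have obtained alternative (a) of Theorem \ref{thm:geom}. From now on we assume instead that
\begin{equation}\label{eq:caseb}
\rho=\frac{n+1}{m}>\frac n\ell.
\end{equation}
Then $m<2\ell$, so there are very free morphisms $f\colon\PP^1\to X$ of degree $m$. Each of them deforms to a good one, and so has anticanonical degree at most $\rho m=n+1$. It follows that
\begin{equation}\label{eq:splitting}
f^*T_X\simeq\cO(2)\oplus\cO(1)^{n-1},
\end{equation}
where $\cO(2)$ is the image of $df$. Borrowing a term from \cite{BBI}, we call these morphisms \emph{quasi-lines}. Evaluation at a point of $\PP^1$ is a smooth map from the space of quasi-lines to $X$. Thus the union $V$ of their images is open.

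\begin{lemma}\label{l:no-short-tail}
Let $\cF$ be the closure of an irreducible family of good morphisms $\PP^1\to X$ of degree $d$ and dimension $\rho d+n$. Then every good break of $\cF$ has $\beta_b\geq m$.
\end{lemma}

\begin{proof}
Otherwise the strict form of Lemma \ref{l:step}, together with Proposition \ref{prop:dimension} applied to $\cF'$, gives $\dim\cF<\rho d+n$.
\end{proof}

Quasi-lines through a general point can degenerate. The next result confines their tails to the complement of $V$. It takes the place of the unsplitness hypothesis in \cite{CMSB}.

\begin{proposition}\label{prop:tails}
Suppose that a one-parameter family of quasi-lines has a good limit $(f,\beta)$ with $f$ non-constant. Then its tails are disjoint from $V$.
\end{proposition}

\begin{proof}
Suppose not. After a base change, the family extends to a family of genus $0$ stable maps over a disc. The special fibre has two distinct non-contracted components $C_0$ and $R$, whose images meet $X^\circ$ and $V$ respectively. We will make $R$ mobile by attaching quasi-lines to it, and then view $C_0$ as part of a tail.

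Fix a large integer $j$. Shrinking the disc, choose $j$ disjoint sections through general points of $R$ that map into $V$. Since evaluation is smooth, we can attach a family of quasi-lines along each section. We call them \emph{teeth}. As they are very free, we may choose them so that each tooth in the special fibre meets $X^\circ$.

The general fibre is now a tree of $j+1$ quasi-lines. It is therefore a smooth point of the stack of genus $0$ stable maps, and it can be smoothed to a free curve. Let $\cM$ be the component containing it. Then
\[
\dim\cM=(j+1)(n+1)+n-3,
\]
and the special fibre $\xi$ also lies in $\cM$.

Let $\nu$ be the node of $\xi$ on $R$ that separates $R$ from $C_0$. In a local chart of $\cM$ at $\xi$, the locus where $\nu$ persists is cut out by one equation. It has dimension $\dim\cM-1$.

On the other hand, the locus where all $j$ nodes at the teeth persist has dimension at most $\kappa+jn$. Here $\kappa$ is the dimension of the stack of genus $0$ stable maps of degree $m$, which does not depend on $j$. Indeed, each tooth adds one parameter for its point of attachment and, by \eqref{eq:splitting}, $n-1$ parameters for a pointed quasi-line through the image of that point.

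So for large $j$ there is a point $\xi'\in\cM$, arbitrarily close to $\xi$, at which $\nu$ persists and the node at some tooth is smoothed. Let $R'$ be the component of $\xi'$ into which $R$ and this tooth have merged. Its image meets $X^\circ$. The subcurve $C'$ attached to $R'$ at $\nu$ is a deformation of the part of $\xi$ beyond $\nu$. So its image also meets $X^\circ$, and its degree is positive and at most $m-\deg R<m$.

Let $\cF$ be the closure of the family of parametrizations of the general members of $\cM$. It has degree $d=(j+1)m$ and dimension $\dim\cM+3=\rho d+n$. Smooth $\xi'$ within $\cM$, and contract all components of the special fibre except $R'$. This gives a limit quasimap in $\cF$ whose morphism is $\xi'|_{R'}$ and whose tail at $\nu$ is the image of $C'$. We have found a good break with $\beta_\nu<m$, contradicting Lemma \ref{l:no-short-tail}.
\end{proof}

\section{The remaining case: $X$ is birational to projective space}\label{sec:projective}

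We keep the notation of Section \ref{sec:quasilines} and the assumption \eqref{eq:caseb}.

\begin{proposition}\label{prop:birational}
There is a birational map $\varphi\colon\PP^n\dashrightarrow X$ taking a general line to a curve of degree $m$.
\end{proposition}

We build $\varphi$ from the quasi-lines through one point, following the outline of \cite{CMSB,Ke}. Fix $x\in V\cap X^\circ$, and choose coordinates with $x=[1:0:\dots:0]$. A quasi-line sending $\infty$ to $x$ is given by a unique tuple of polynomials $s=(s_0(t),\dots,s_N(t))$ in which $s_0$ is monic of degree $m$ and the other $s_i$ have smaller degree. A unique translation in $t$ removes the $t^{m-1}$ term of $s_0$.

By \eqref{eq:splitting}, the tuples normalized in this way form a smooth scheme of pure dimension $n$. Let $\cA^\circ$ be one of its components, and let $\cA$ be the normalization of its closure in the affine space of coefficients.

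The group $\GG_m$ acts by $s(t)\mapsto u^ms(t/u)$, with positive weights on the coefficients. So $\cA$ is a normal affine cone. Its vertex $0$ is the only point lying over the tuple $(t^m,0,\dots,0)$. Each $a\in\cA$ defines a quasimap $(f_a,\beta)$ with no base point at $\infty$ and with $f_a(\infty)=x$. In particular this quasimap is good.

\begin{lemma}\label{l:free}
If $a\neq0$, then $f_a$ is birational onto a curve, and $a$ has trivial stabilizer in $\GG_m$.
\end{lemma}

\begin{proof}
Suppose that $f_a$ is constant. By \eqref{eq:tail} and $m<2\ell$, there is exactly one base point $b$. Then $s=((t-b)^m,0,\dots,0)$, and the normalization of $s_0$ forces $b=0$. So $a=0$.

If $f_a$ is not constant, it is birational onto its image by (i), since its degree is less than $2\ell$. An element $u$ of the stabilizer satisfies $f_a(t/u)=f_a(t)$, so $u=1$.
\end{proof}

Give $t$ weight $1$ and put
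\[
U=\Proj\CC[\cA][t]=\big((\cA\times\mathbb A^1)\smallsetminus\{(0,0)\}\big)/\GG_m.
\]
This is a normal projective variety of dimension $n$. The action is free by Lemma \ref{l:free}, so $\cO_U(1)$ is an ample line bundle. The chart $t\neq0$ is $\cA$, and we write $o\in U$ for its vertex. For $a\neq0$ the points $(a,t)$, together with $o$, form a curve that we call a \emph{ruling}.

The $s_i(t)$ are sections of $\cO_U(m)$. They define a rational map $\varphi\colon U\dashrightarrow X$, which restricts to $f_a$ on the ruling of $a$. Let $\Bs$ be their common zero locus. We regard $\varphi$ as a morphism on $U\smallsetminus\Bs$, and note that $\varphi(o)=x$.

\begin{lemma}\label{l:finite}
The morphism $\varphi^{-1}(V)\to V$ is finite and surjective.
\end{lemma}

\begin{proof}
Let $(w,y)$ lie in the closure of the graph of $\varphi$, with $w=(a,b)\in\Bs$. Then $a\neq0$, and $y$ lies on the tail at $b$ of a family of quasi-lines with limit $a$. By Proposition \ref{prop:tails}, $y\notin V$. Hence $\varphi^{-1}(V)\to V$ is proper. It is finite because $\varphi^*L$ is the restriction of the ample bundle $\cO_U(m)$. It is surjective because both sides have dimension $n$.
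\end{proof}

\begin{lemma}\label{l:pn}
We have $(U,\cO_U(1))\simeq(\PP^n,\cO(1))$.
\end{lemma}

\begin{proof}
We show that $\varphi$ has local degree $1$ at $o$. Choose a proper closed subset $Z\subset V$ such that $\varphi$ is \'etale over $V\smallsetminus Z$, and such that every point over $V\smallsetminus Z$ has the form $(a,t)$ with $a\in\cA^\circ$. Fix $a\in\cA^\circ$ such that the curve $C=f_a(\PP^1)\subset V$ is not contained in $Z$.

We claim that every irreducible curve $G\subseteq\varphi^{-1}(C)$ through $o$ is a ruling. By Lemma \ref{l:finite}, $G$ is complete and maps onto $C$. Its normalization $\widetilde G$ therefore has a finite map $g\colon\widetilde G\to\PP^1$ with $\varphi=f_a\circ g$. Comparing $L$-degrees shows that $\cO_U(1)$ has degree $\deg g$ on $\widetilde G$.

Differentiating $\varphi$ with respect to $t$ gives a homomorphism $\cO_U(1)\to\varphi^*T_X$. It vanishes at $o$, because $\varphi(0,t)=x$ for all $t\neq0$. Using \eqref{eq:splitting}, we obtain on $\widetilde G$ a homomorphism
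\[
\cO_U(1)|_{\widetilde G}\longrightarrow g^*\big(f_a^*T_X/T_{\PP^1}\big)\simeq g^*\cO(1)^{n-1}.
\]
Each of its components is a map between line bundles of equal degree, and has a zero. So it vanishes identically. As $\varphi$ is \'etale at a general point of $G$, this says that $G$ is tangent there to the ruling. Hence $G$ is a ruling, as claimed.

Let $\delta$ be the local degree of $\varphi$ at $o$. For large $|t|$, the point $f_a(t)$ has exactly $\delta$ preimages near $o$, and they tend to $o$ as $t\to\infty$. By the claim, they lie on finitely many rulings. Each of these belongs to some $a'\in\cA^\circ$ with $f_{a'}(\PP^1)=C$. So $f_{a'}=f_a\circ\mu$ for an automorphism $\mu$ of $\PP^1$, and the preimage on this ruling is $(a',\mu^{-1}(t))$.

If this preimage tends to $o$, then $\mu(\infty)=\infty$. The normalization of $s_0$ then forces $\mu\in\GG_m$, so $a'$ and $a$ give the same ruling. Therefore $\delta=1$.

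Since $X$ is smooth, $\varphi$ is a local isomorphism at $o$. So $\cA$ is smooth at its vertex, and $\CC[\cA]$ is a polynomial ring on $n$ homogeneous generators. They all have weight $1$ by Lemma \ref{l:free}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:birational}]
Identify $U$ with $\PP^n$. The open set $U'=\varphi^{-1}(V)$ contains a general ruling, which is a line. So the complement of $U'$ has codimension at least $2$.

The Jacobian of $\varphi$ is a non-zero section of $K_{U'}-\varphi^*K_X$. By \eqref{eq:splitting} this line bundle has degree $0$ on a general ruling, so it is trivial and the Jacobian has no zeros. Thus $U'\to V$ is finite \'etale. As $U'$ is simply connected, the cover is Galois. Its automorphisms preserve $\cO(1)$, and so extend to linear automorphisms of $\PP^n$.

Suppose that one of them has order $r>1$. We argue as in the treatment of $\PP^n/\mu_r$ in \cite[\S6]{MS}. Diagonalize the automorphism, with eigenvalues $\zeta^{w_0},\dots,\zeta^{w_n}$ for a primitive $r$-th root of unity $\zeta$. The $n+1$ residues $w_i$ leave a gap of length at least $r/(n+1)$ in $\RR/r\mathbb Z$. After multiplying the matrix by a scalar, we may therefore assume that
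\[
0\leq w_i\leq\frac{nr}{n+1}\quad\text{for all }i.
\]
For a general point $y\in\PP^n$, the non-constant map $t\mapsto\varphi([t^{w_0}y_0:\dots:t^{w_n}y_n])$ has degree at most $m\max w_i$. It is invariant under $t\mapsto\zeta t$. Its image is thus a rational curve meeting $X^\circ$, of degree at most $\frac{nm}{n+1}<\ell$. This contradicts (i).

So $\varphi$ is birational. A general line lies in $U'$, and its image has degree $m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:geom}]
If $n=1$, then $X=\PP^1$ and (b) holds. If $n\geq2$ and $L$ is ample, we may scale $L$ to be very ample, and the theorem follows from Propositions \ref{prop:psef} and \ref{prop:birational}.

Now let $L$ be nef and big, and suppose that (a) fails. Put $L_\epsilon=L+\epsilon A$ with $A$ ample. For small rational $\epsilon>0$, alternative (a) also fails for $L_\epsilon$. So there is a birational map $\varphi$ for which the $L$-degree $d$ of the image of a general line satisfies $d<\frac{n+1}{n}\ell(L_\epsilon)$. The $L$-degrees of curves form a discrete set, so $d\leq\frac{n+1}{n}\ell$ once $\epsilon$ is small enough. If equality held, Lemma \ref{l:lines} would apply with $c=\ell/n$ and $\theta=0$, and would give (a). Hence (b) holds.
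\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:fano}]
Let $\pi\colon X\to Y$ be a resolution and put $L=-\pi^*K_Y$. The variety $X$ is uniruled, since $K_X$ is not pseudo-effective. If $\ell(L)\leq n$, limits of a covering family give the required curves through every point. So suppose that $\ell(L)>n$. Pushing forward to $Y$ rules out alternative (a). Thus (b) holds, and Lemma \ref{l:lines} applies with $\theta>0$.

Pushing the relation of that lemma forward to $Y$ shows that $(1-c)(-K_Y)$ is $\QQ$-linearly equivalent to a non-zero effective divisor. So $c<1$. With $R=K_W-q^*K_{\PP^n}$, we have
\[
K_W+p^*L\sim_\QQ(d-n-1)q^*H+(1-c)R+E.
\]
As $Y$ is canonical, the left side is $\QQ$-linearly equivalent to an effective divisor exceptional over $Y$. Pushing forward to $\PP^n$ gives $d\geq n+1$. Pushing forward to $Y$ then shows that $R$ is exceptional over $Y$.

The support of $R$ contains every $q$-exceptional divisor, so every prime divisor of $Y$ comes from one of $\PP^n$. Therefore $\mathrm{Cl}(Y)$ is the quotient of $\mathrm{Cl}(\PP^n)=\mathbb Z$ by the classes of the divisors contracted by $\PP^n\dashrightarrow Y$. Since $Y$ is projective, there are none. So $Y$ and $\PP^n$ are isomorphic in codimension $1$. Comparing anticanonical rings gives $Y\simeq\PP^n$, a contradiction.
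\end{proof}

\section{Finding the curve over the ground field}\label{sec:field}

On a split toric variety, any curve through $P$ can be traded for one defined over $k$.

\begin{proof}[Proof of Corollary \ref{cor:toric}]
There is a curve $C_1$ through $P$, defined over $\kbar$, with $D\cdot C_1\leq\alpha_{P,\{x_i\}}(D)$ for all dense sequences. If $D$ is big, this is Theorem \ref{thm:main}. If not, the polytope of $D$ lies in a hyperplane, so the closure of some one-parameter subgroup has degree $0$. A limit of its translates gives a curve of degree $0$ through $P$. This suffices, since $D$ is semiample and hence $\alpha\geq0$.

Replace $X$ by the smallest orbit closure containing $C_1$, and let $T$ be its torus. For a cocharacter $u$ of $T$, put $\eta(u)=\max_{w\in\Pi}(-\langle w,u\rangle)$, where $\Pi$ is the polytope of $D$. Orders of vanishing of characters attach a cocharacter $u_z$ to each point $z$ of the normalization of $C_1$. We have $\sum u_z=0$ and $D\cdot C_1=\sum\eta(u_z)$. Since $\eta$ is subadditive,
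\[
\eta(u_z)+\eta(-u_z)\leq D\cdot C_1\quad\text{for every }z.
\]
If $P\in T$, choose any $z$ with $u_z\neq0$. Otherwise choose $z$ over $P$; then $u_z$ lies in the relative interior of the cone of the orbit of $P$.

In either case, the closure $C$ of a suitable $T(k)$-translate of $u_z(\GG_m)$ passes through $P$. It is unibranch there, because its two ends lie in different orbits. By Theorem \ref{thm:curve},
\[
\alpha_{P,C}(D)\leq D\cdot C\leq\eta(u_z)+\eta(-u_z)\leq D\cdot C_1.\qedhere
\]
\end{proof}

We finish by showing that the word ``split'' cannot be removed from Corollary \ref{cor:toric}, nor the extension $k'$ from Theorem \ref{thm:vojta}. Take $k=\QQ$ with its real place, and let $X\subset\PP^3$ be the cubic surface
\[
x^3+7y^3+49z^3-21xyz=w^3.
\]
The left side is the norm form of $K=\QQ(\vartheta)$, where $\vartheta^3=7$. So $X$ is toric under the norm one torus $T$ of $K$, and over $\overline\QQ$ it is $\PP^2/\mu_3$. Let $P=[1:0:0:1]$ be the identity of $T$, and let $D=-K_X=\cO_X(1)$.

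\begin{proposition}
There is a Zariski dense sequence with $\alpha_{P,\{x_i\}}(D)\leq2$, while $\alpha_{P,C}(D)>2$ for every curve $C$ defined over $\QQ$.
\end{proposition}

\begin{proof}
Let $F$ be the real cubic subfield of $\QQ(\zeta_7)$, and let $\sigma$ generate its Galois group. The element $\varpi=2-\zeta_7-\zeta_7^{-1}$ has norm $7$. Letting $\vartheta$ act by $\xi\mapsto\varpi\sigma(\xi)$ therefore makes $F$ a one-dimensional $K$-vector space, which we identify with $K$.

The finite morphism $\PP^2=\PP(K)\to X$ given by $\xi\mapsto[\xi^3:N_{K/\QQ}(\xi)]$ is invariant under $\vartheta$, and it pulls $D$ back to $\cO(3)$. The three primitive idempotents of $F\otimes\RR$ are conjugate real points of $\PP^2$, permuted cyclically by $\vartheta$. Their common image is thus a rational point. It lies in $T$, because the three points span $\PP^2$ and each boundary line is $\vartheta$-stable. After a translation by $T(\QQ)$, we may assume that this image is $P$.

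By Dirichlet's theorem, one of the three points is approximated by rational points of $\PP^2$ at distance $O(H^{-3/2})$, where $H$ is the usual height. Their images give a sequence with $\alpha_{P,\{x_i\}}(D)\leq2$. Once the second assertion is proved, no subsequence can lie on a curve, so the sequence is dense.

The tangent plane $x=w$ cuts out the cubic $N$ given by $y^3+7z^3=3xyz$. It has a node at $P$ with rational tangents $y=0$ and $z=0$, so $\alpha_{P,N}(D)=3$. Suppose that $C\neq N$ is an irreducible curve with $\alpha_{P,C}(D)\leq2$. Then $C$ is rational, and Theorem \ref{thm:curve} gives a branch $Q$ with
\[
2r_Qm_Q\geq D\cdot C=N\cdot C\geq2\mult_PC\geq2r_Qm_Q.
\]
So equality holds throughout. Thus $C$ meets $N$ only at $P$, it shares no tangent with $N$ there, and it has either one branch or two conjugate branches at $P$.

Some even multiple of $C$ is cut out by a form $G$ over $\QQ$. Let $e$ be the degree of $G$, and let $M$ be the multiplicity of this multiple at $P$. Then $3e=2M$. In the chart $w=1$, the leading term of $G|_X$ at $P$ is
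\[
c_0(y^2+c_1yz+c_2z^2)^{M/2}\qquad\text{with }c_0,c_2\in\QQ^\times.
\]
Parametrize $N$ by $y=3t^2/(t^3+7)$ and $z=3t/(t^3+7)$. On $N$ the form $G$ vanishes only at $t=0$ and $t=\infty$, to order $M$ at each. Hence $G/w^e$ restricts to $c_3t^M/(t^3+7)^e$ for a constant $c_3$.

Comparing leading terms at $t=\infty$ gives $c_3=3^Mc_0$. Comparing them at $t=0$ then gives $c_2^{M/2}=7^{M-e}=7^{M/3}$. So $\ord_7(c_2)=2/3$, which is impossible.
\end{proof}

\end{document}
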